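\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem*{conjecture*}{Putman--Wieland conjecture}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Fix}{\mathsf{Fix}}
\newcommand{\Alt}{\mathsf{Alt}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}

\begin{document}
\title[On the Putman--Wieland conjecture]{On the Putman--Wieland conjecture for covers of exponential degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

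\begin{abstract}
Over a surface of genus $g\geq 20000$, the Putman--Wieland conjecture is true for all covers of degree at most $2^{g/400}$.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g$ with finitely many (possibly no) points removed. Our main result reads as follows.

\begin{theorem*}
Let $g\geq 20000$. Every connected cover of $\Sigma$ of degree at most $2^{g/400}$ satisfies the Putman--Wieland conjecture. In a finite Galois cover of arbitrary degree, so does every isotypic component that belongs to an irreducible representation of the deck group of dimension at most $2^{g/400}$.
\end{theorem*}

The conjecture arose from the question of whether a subgroup of finite index in a mapping class group can map onto $\mathbb{Z}$.

\subsection{Higher Prym representations and the Putman--Wieland conjecture}

Put $\pi=\pi_1(\Sigma,*)$. Let $\Mod$ be the group of mapping classes of $\Sigma$ that fix $*$ and each puncture; it acts on $\pi$. A subgroup $\pi'\leq\pi$ of finite index defines a cover $\Sigma'$, and filling in the punctures of $\Sigma'$ gives a closed surface $\overline{\Sigma'}$. The stabiliser of $\pi'$ has finite index in $\Mod$ and acts on $H_1(\overline{\Sigma'};\QQ)$. This action is called a higher Prym representation.

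The following was conjectured in \cite{PW}. There the case $g=2$ was included, but Markovi\'c \cite{Mar} found a counterexample in that genus.

\begin{conjecture*}
If $g\geq 3$, then every nonzero vector of $H_1(\overline{\Sigma'};\QQ)$ has an infinite orbit.
\end{conjecture*}

By Poincar\'e duality, $H_1(\overline{\Sigma'};\QQ)$ embeds equivariantly in $H^1(\pi';\CC)$. We prove the Main Theorem for this larger space. The main earlier results known to us are these.

\begin{theorem}
The conjecture is true in each of the following situations.
\begin{itemize}
\item \cite{Loo} Abelian covers of closed surfaces.
\item \cite{GLLM} Galois covers of closed surfaces whose monodromy extends over a handlebody and is redundant on its free fundamental group.
\item \cite{MT,KM} Covers with a sufficiently large first Laplace eigenvalue, and, for large $g$, asymptotically almost all covers as the degree grows.
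\item \cite{LL1,LL2} Isotypic components of Galois covers that belong to irreducible representations of dimension less than $g$.
\end{itemize}
\end{theorem}

The last result, due to Landesman and Litt, is the closest to ours. As far as we know, it is the best bound available when nothing is assumed about the cover except its size. Its proof uses Hodge theory and vector bundles on curves. We replace the linear bound by an exponential one, and our proof is elementary. We do not prove the conjecture for all covers, and we add nothing for $g<20000$. The constants have not been optimised.

\subsection{Connections of the conjecture}

We mention two.
\begin{itemize}
\item Ivanov conjectured that finite-index subgroups of mapping class groups of genus at least $3$ have finite abelianisation. By \cite{PW}, the two conjectures are equivalent up to a shift in the genus and in the number of punctures and boundary components.
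\item Applied to adjoint representations, the absence of finite orbits in twisted cohomology is a rigidity statement. It is one of the ingredients in the proof that representations of $\pi$ of rank less than $\sqrt{g+1}$ with a finite $\Mod$-orbit have finite image \cite{LL1}. That proof restricts the rank at other places too, and we do not claim to improve its conclusion.
\end{itemize}
In the direction of the first, we obtain the following. Here $\pi$ is identified with the point-pushing subgroup of $\Mod$.

\begin{cor}\label{cor:ivanov}
Let $g\geq 20000$ and let $\Gamma\leq\Mod$ have finite index. If $[\pi:\pi\cap\Gamma]\leq 2^{g/400}$, then every homomorphism $\Gamma\to\QQ$ vanishes on $\pi\cap\Gamma$.
\end{cor}

\subsection{Affine actions}

Let $V$ be an orthogonal representation of $\pi$. A class in $H^1(\pi;V)$ defines an action of $\pi$ by affine isometries with linear part $V$. The class is zero precisely when this action fixes a point. We say that an action $\rho$ has a \emph{finite orbit} if the actions $\rho\circ\varphi$, $\varphi\in\Mod$, fall into finitely many classes under equivariant isometry. The Main Theorem will be deduced from a fixed point theorem.

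\begin{theorem}\label{thm:affine}
Let $g\geq 20000$, and let $\pi$ act isometrically on a Euclidean space of dimension at most $2^{1+g/400}$. Suppose that the action has a finite orbit and that its linear part fixes no nonzero vector. Then the action fixes a point.
\end{theorem}

The linear part need not have finite image here.

\subsection{Representations of larger dimension}

The dimension enters our argument only through a spectral gap on a small subsurface (Proposition~\ref{prop:gap}). That proposition cannot be extended beyond exponential dimension, as the regular representation of $(\mathbb{Z}/2)^{2g}$ shows. However, the rest of the proof is free of the dimension (Proposition~\ref{prop:fixed}), and the gap can sometimes be obtained in another way. The next result is an example. It depends on the classification of finite simple groups, which is used nowhere else in this paper.

\begin{cor}\label{cor:alt}
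There is an absolute constant $C$ such that the Putman--Wieland conjecture holds for every Galois cover with deck group $\Alt(d)$ or $\Sym(d)$, $d\geq 3$, as soon as $g\geq C(\log d)^5$.
\end{cor}

\subsection{Proof outline}

Our argument resembles the way in which Busch, Pengitore, Schillewaert and Van Maldeghem \cite{BPSV}, following Evans \cite{Evans}, prove that generating tuples of the small Ree groups become redundant; see also \cite{AG}, and \cite{CDM} for redundancy in compact groups. They compare the subgroups generated by different subtuples. Nielsen moves make one such subgroup at least as large as another. Once the orders agree the subgroups coincide, and so a proper subtuple already generates the whole group.

We also compare two subtuples $B$ and $B'$, which lie on disjoint subsurfaces. The order of a subgroup is replaced by a number $e(B)\geq 0$ that measures how far certain almost fixed points of $B$ are from being fixed. We show that usually $e(B')\leq e(B)/2$. Since the two subtuples can be exchanged, both numbers must vanish. It then follows that a short subtuple has the same fixed points as all of $\pi$.

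On a surface one cannot multiply a generator by an arbitrary word in the others. We only use the three moves of Section~\ref{sec:surfaces}, and we compensate by averaging over the finite orbit. The proof has three steps. In Section~\ref{sec:displacement} we show that a point which is moved little by a few loops lies near a point which is moved exponentially less by the remaining loops. In Section~\ref{sec:eigenvalues} we make the comparison for the linear part and obtain a spectral gap. In Section~\ref{sec:fixed} we repeat it for the affine action.

Several tools have well-known antecedents. Ordered products of disjoint loops are used to study finite quotients of surface groups in \cite{DT}. Lemma~\ref{lem:generation} rests on the random subproducts of \cite{BCFLS}. Lemma~\ref{lem:average} is in the spirit of the projection theorem for IP-systems \cite{FK}, and of fixed point theorems proved by decreasing an energy \cite{IN}. Proposition~\ref{prop:gap} resembles the theorem of Alon and Roichman \cite{AR}, but our group elements are not independent.

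\medskip
\noindent{\bf Convention.} Groups act on the right, and maps are composed from left to right. Euclidean spaces are real and finite-dimensional.

\section{Nielsen moves on a surface}\label{sec:surfaces}

\subsection{General notation}

We write $d$ for Euclidean distance and $\Fix(X)$ for the set of common fixed points of a tuple $X$ of isometries. If $V$ is a Euclidean vector space, then $\End(V)$ carries the Hilbert--Schmidt norm. An orthogonal map of $V$ acts isometrically on $\End(V)$ by right multiplication.

For a tuple $X$ of orthogonal maps of $V$, put
\[
Q_X(v)=\sum_{x\in X}\|vx-v\|^2 .
\]
The kernel of this quadratic form is $\Fix(X)$. We denote by $\nu_X(t)$ the number of its eigenvalues that are at most $t$, counted with multiplicity. If $X$ consists of affine isometries, then $Q_X$ refers to their linear parts.

\subsection{Standard sequences}

A sequence $(\gamma_1,\ldots,\gamma_k)$ in $\pi$ is \emph{standard} if it is represented by simple loops with the following properties. The loops meet only in $*$, and the complement of their union is connected. Their ends appear around $*$ in the positive cyclic order
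\[
\text{start of }\gamma_1,\ \text{end of }\gamma_1,\ \ldots,\ \text{start of }\gamma_k,\ \text{end of }\gamma_k .
\]
A cyclic rotation of a standard sequence is standard. We consider three \emph{moves} on sequences of group elements.
\begin{itemize}
\item \emph{Deleting}: remove an entry.
\item \emph{Merging}: replace consecutive entries $u,v$ by the single entry $uv$.
\item \emph{Braiding}: replace consecutive entries $u,v$ by $uvu^{-1},u$.
\end{itemize}

\begin{lem}\label{lem:standard}
The group $\Mod$ is transitive on the standard sequences of a given length. Each move takes standard sequences to standard sequences.
\end{lem}

\begin{proof}
A regular neighbourhood of a standard sequence of length $k$ is a sphere with $k+1$ holes. Its complement is connected, has genus $g-k$, and contains all punctures. Given two standard sequences of length $k$, there is an orientation-preserving homeomorphism between their neighbourhoods that matches the loops. By the classification of surfaces it extends to $\Sigma$, fixing each puncture; see \cite[Section~1.3]{FM}.

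Deleting a loop does not disconnect the complement. For merging, the end of $u$ and the start of $v$ are adjacent at $*$. So $uv$ can be pushed off $*$ at that corner, and again the complement stays connected. Braiding is induced by a half twist of the neighbourhood that interchanges two of its holes.
\end{proof}

We fix generators of $\pi$ as follows. Let $p$ be the number of punctures. Build $\Sigma$ from a disc around $*$ by attaching $g$ one-holed tori and then $p$ once-punctured discs along consecutive boundary arcs, and capping off the result. In the $i$th torus choose a nonseparating simple loop $a_i$. Let $b_i$ be its image under a Dehn twist about a curve of that torus which crosses $a_i$ once. Let $c_j$ be a simple loop around the $j$th puncture. All these loops are oriented so that the start precedes the end. Together they generate $\pi$.

Every sequence obtained by choosing $a_i$ or $b_i$ for each $i$ is standard. It remains standard if its last entry is multiplied on the right by a product of distinct $c_j$ in increasing order. Indeed, the loops are simple and in the correct cyclic order, and each is crossed once by a curve in its own torus that misses the others.

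\subsection{Random configurations}

A \emph{configuration} $(y;x_1,\ldots,x_N)$ consists of a point $y$ and isometries $x_i$ of one Euclidean space, and is considered up to isometry. The point may be omitted. A random configuration, always assumed to take finitely many values, is called \emph{invariant} if the following holds. Whenever a fixed succession of moves turns $(x_1,\ldots,x_N)$ into $(x_1',\ldots,x_k')$, the configurations $(y;x_1',\ldots,x_k')$ and $(y;x_1,\ldots,x_k)$ have the same law.

Let $\rho$ be an action of $\pi$ with a finite orbit. Choose a normal subgroup $\Gamma$ of finite index in $\Mod$ that fixes the class of $\rho$, and let $\varphi$ be uniformly distributed in $\Mod/\Gamma$. We call $\rho\circ\varphi$ the \emph{random translate} of $\rho$. By Lemma~\ref{lem:standard}, its values on a standard sequence form a random configuration whose law depends only on the length of the sequence. In particular,
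\begin{equation}\label{eq:x}
x_i=\rho(\varphi(a_i)),\qquad 1\leq i\leq N,
\end{equation}
defines an invariant configuration for each $N\leq g$. For an orthogonal representation we may add the point $y=0$.

\begin{obs}\label{obs:invariant}
Let $(y;x_1,\ldots,x_N)$ be invariant, with or without the point $y$.
\begin{enumerate}
\item Condition on an event determined by $(y;x_1,\ldots,x_s)$. On that event, let $y'$ be a point determined by $(y;x_1,\ldots,x_s)$, equivariantly under isometries. Then $(y';x_{s+1},\ldots,x_N)$ is invariant. For orthogonal maps of $V$, the same is true if $y'$ is chosen in $\End(V)$.
\item Let $X$ and $X'$ be disjoint segments of $(x_1,\ldots,x_N)$. The joint law of the isometry class of $X$ and the isometry class of $X'$ depends only on the lengths of $X$ and $X'$, and not on which of them comes first.
\end{enumerate}
\end{obs}

\begin{proof}
For (1), apply the definition to moves that leave the first $s$ entries alone. For (2), delete all other entries, and suppose that $X$ comes first. If $u$ is the product of the entries of $X$, then repeated braiding turns $(X,X')$ into $(uX'u^{-1},X)$. The tuples $X'$ and $uX'u^{-1}$ have the same isometry class.
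\end{proof}

\subsection{A redundancy lemma}

The last lemma of this section says that if one more loop rarely changes the fixed set of a subtuple, then the whole group rarely does.

\begin{lem}\label{lem:generation}
Let $\rho$ have a finite orbit, let $g\geq 2n$, and let the $x_i$ be as in \eqref{eq:x}. Suppose that
\[
\PP\big(\Fix(x_1,\ldots,x_n)\neq\Fix(x_1,\ldots,x_{n+1})\big)\leq\eta .
\]
Then $\Fix(x_1,\ldots,x_n)=\Fix(\rho(\pi))$ with probability at least $1-10\eta$.
\end{lem}

\begin{proof}
Let $H\leq\pi$ and $w_0,w_1,\ldots,w_m\in\pi$. For $J\subseteq\{1,\ldots,m\}$, let $w_J$ be the product of the $w_j$, $j\in J$, in increasing order. If some $w_j$ with $j\geq1$ lies outside $H$, then so do at least half of the elements $w_0w_J$. To see this, take the largest such $j$. For $j\notin J$, the elements $w_0w_J$ and $w_0w_{J\cup\{j\}}$ have the form $uh$ and $uw_jh$ with $h\in H$. They cannot both lie in $H$.

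Now let $\pi$ act by the random translate of $\rho$. Let $F$ be the fixed set of $a_1,\ldots,a_n$, and let $H$ be its pointwise stabiliser. If $(a_1,\ldots,a_n,w)$ is standard, then $\PP(w\notin H)\leq\eta$. This applies to all nonempty increasing products of the $a_i$ with $i>n$, to those of the $b_i$ with $i>n$, and to all elements $a_gc_J$. By the first paragraph, each of the three families $(a_i)_{i>n}$, $(b_i)_{i>n}$ and $(c_j)_j$ lies in $H$ with probability at least $1-2\eta$.

Let $F'$ be the fixed set of $a_{n+1},\ldots,a_{2n}$. Using cyclic rotation, the same argument shows that each of the families $(a_i)_{i\leq n}$ and $(b_i)_{i\leq n}$ fixes $F'$ pointwise with probability at least $1-2\eta$. If all five events occur, then $F\subseteq F'$, and every generator of $\pi$ fixes $F$ pointwise.
\end{proof}

\section{Reduction to small displacements}\label{sec:displacement}

Throughout this section $(y;x_1,\ldots,x_N)$ is an invariant configuration. We write $|x|=d(yx,y)$, so that $|x^{-1}|=|x|$ and $|uv|\leq|u|+|v|$. We also put $\mu_j=\max_{i\leq j}|x_i|$ and $\mu_0=0$. No estimate in this section depends on the dimension.

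The first lemma says that a later entry is very unlikely to move $y$ much further than the earlier ones do.

\begin{lem}\label{lem:tail}
For $0\leq j<i\leq N$ we have $\PP\big(|x_i|>(3j+1)\mu_j\big)\leq 2^{-j}$.
\end{lem}

\begin{proof}
By deleting entries we may assume that $i=j+1$. Call the probability $p_j$. It suffices to show that $2p_{j+1}\leq p_j$ when $j+2\leq N$. Put $\Lambda=3j+1$, $u=x_{j+1}$ and $v=x_{j+2}$, and consider the disjoint events
\[
A_1=\{|v|>(\Lambda+1)\max(\mu_j,|u|)\},\qquad
A_2=\{|u|>(\Lambda+1)\max(\mu_j,|v|)\}.
\]
On each of them $|uv|>\Lambda\mu_j$. Merging $u$ and $v$ therefore gives $\PP(A_1)+\PP(A_2)\leq p_j$.

The event $A=\{|v|>(\Lambda+3)\max(\mu_j,|u|)\}$ has probability $p_{j+1}$ and is contained in $A_1$. Moreover, on $A$ we have
\[
|uvu^{-1}|\geq|v|-2|u|>(\Lambda+1)\max(\mu_j,|u|).
\]
So on $A$ the braided pair $(uvu^{-1},u)$ satisfies the condition that defines $A_2$. Hence $\PP(A_2)\geq p_{j+1}$ as well.
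\end{proof}

Next we improve the point $y$ by averaging. Put $y_0=y$, and let $y_{t+1}$ be the mean of the eight points $y_tx_i$ with $16t+9\leq i\leq 16t+16$. Since isometries are affine maps,
\begin{equation}\label{eq:convex}
y_t\text{ is a convex combination of points }yx_{i_1}\cdots x_{i_t}\text{ with }i_1,\ldots,i_t\leq 16t .
\end{equation}

\begin{lem}\label{lem:average}
Let $\theta\geq0$ and $\ell\geq1$. Let $A$ be the event $\{\mu_N\leq\theta\}$, and put $\delta=1-\PP(A)$. Then for $16\ell<k\leq N$ we have
\[
\EE\big[1_A\,d(y_\ell x_k,y_\ell)^2\big]\leq 16\ell^2\theta^2\,(2^{-\ell}+10\delta).
\]
\end{lem}

\begin{proof}
Put $\kappa=16\ell^2\theta^2$. For $t<\ell$ and $16t<j<i\leq N$, define
\[
\Delta_t=\EE\big[\min\big(\kappa,\ d(y_tx_j,y_tx_i)^2\big)\big].
\]
By Observation~\ref{obs:invariant}(1), this number does not depend on $j$ and $i$. It also does not change if $x_i$ is replaced by $x_ix_k$ with $k>i$. On $A$, all these points lie within $(\ell+1)\theta$ of $y$ by \eqref{eq:convex}, so their squared distances are at most $\kappa$. Hence
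\begin{equation}\label{eq:delta}
\Delta_t-\kappa\delta\leq\EE\big[1_A\,d(y_tx_j,y_tx_i)^2\big]\leq\Delta_t,
\end{equation}
and the same holds with $x_ix_k$ in place of $x_i$.

For a family $U$ of eight points with mean $\overline U$, put $\Var(U)=\frac1{128}\sum_{u,u'\in U}d(u,u')^2$. Any two such families satisfy
\begin{equation}\label{eq:variance}
d(\overline U,\overline W)^2=\frac1{64}\sum_{u\in U,\,w\in W}d(u,w)^2-\Var(U)-\Var(W).
\end{equation}
Take for $U$ the points $y_tx_j$ with $16t+1\leq j\leq16t+8$, and for $W$ the points $y_tx_i$ with $16t+9\leq i\leq 16t+16$. Thus $\overline W=y_{t+1}$. Let $z$ be either the identity or an entry $x_k$ with $k>16t+16$. As $z$ is an isometry, $\Var(Wz)=\Var(W)$. Each variance has $56$ off-diagonal terms. So \eqref{eq:delta}, together with \eqref{eq:variance} for $U$ and $Wz$, gives
\[
\EE\big[1_A\,d(\overline U,y_{t+1}z)^2\big]\leq\Delta_t-\tfrac78(\Delta_t-\kappa\delta)\leq\tfrac18\Delta_t+\kappa\delta .
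\]
For any two such elements $z,z'$, the triangle inequality through $\overline U$ now yields
\begin{equation}\label{eq:step}
\EE\big[1_A\,d(y_{t+1}z,y_{t+1}z')^2\big]\leq\tfrac12\Delta_t+4\kappa\delta .
\end{equation}
In particular $\Delta_{t+1}\leq\frac12\Delta_t+5\kappa\delta$ if $t+1<\ell$. Since $\Delta_0\leq\kappa$, induction shows that $\Delta_t\leq\kappa(2^{-t}+10\delta)$. Finally, apply \eqref{eq:step} with $t=\ell-1$, $z=x_k$ and $z'=1$.
\end{proof}

Together, the two lemmas give a statement in which no scale is fixed in advance.

\begin{prop}\label{prop:contract}
Let $\ell\geq1$ and $N>17\ell$. With probability at least $1-12N^22^{-\ell/2}$ there is a point $y'$ such that
\[
d(y',y)\leq4\ell^2\mu_\ell\qquad\text{and}\qquad d(y'x_k,y')\leq16\ell^22^{-\ell/4}\mu_\ell\quad\text{for all }k>17\ell .
\]
\end{prop}

\begin{proof}
Condition on $(y;x_1,\ldots,x_\ell)$. Apply Lemma~\ref{lem:average} to $(y;x_{\ell+1},\ldots,x_N)$ with $\theta=4\ell\mu_\ell$, and let $y'$ be the resulting point $y_\ell$. The number $\delta$ is now a conditional probability, and $\EE\delta\leq N2^{-\ell}$ by Lemma~\ref{lem:tail}. On the event $A$ we have $d(y',y)\leq\ell\theta$ by \eqref{eq:convex}.

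Fix $k>17\ell$. By Markov's inequality, the conditional probability that $A$ occurs and $d(y'x_k,y')>4\ell\theta\,2^{-\ell/4}$ is at most $2^{\ell/2}(2^{-\ell}+10\delta)$. If $\theta=0$, this probability is zero. Averaging over the condition and summing over $k$ gives at most $11N^22^{-\ell/2}$. It remains to add the probability that $A$ fails, which is at most $N2^{-\ell}$.
\end{proof}

\section{Eliminating the small eigenvalues}\label{sec:eigenvalues}

In this section we show that, for an orthogonal representation of at most exponential dimension, a short random standard sequence has the same fixed vectors as $\pi$ and no small nonzero eigenvalues.

From now on $\ell\geq250$ is an integer, $n=16\ell$ and $g\geq5n=80\ell$. With $x_i$ as in \eqref{eq:x}, we put
\[
S=(x_1,\ldots,x_n),\qquad B=(x_1,\ldots,x_{2n}),\qquad B'=(x_{3n+1},\ldots,x_{5n}),
\]
and
\[
\tau=\frac1{4\ell^2},\qquad\sigma=2^{-\ell/2},\qquad\varepsilon=10^{-6}.
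\]
Note that $\sigma<\tau$. We will bound several expressions of the form $C\ell^a2^{-b\ell}$. Each of them decreases for $\ell\geq250$, so it need only be checked at $\ell=250$. For instance, if $N\leq5n$, then the exceptional probability in Proposition~\ref{prop:contract} is less than $\varepsilon$.

For the rest of this section, $\rho$ is an orthogonal representation with a finite orbit on a space $V$ of dimension $D\leq2^{\ell/4}$. We first show that disjoint subtuples have equally many small eigenvalues.

\begin{lem}\label{lem:count}
Let $X$ and $X'$ be disjoint segments of $(x_1,\ldots,x_{5n})$, each of length at least $n$. With probability at least $1-2\varepsilon$,
\[
\nu_X(\sigma)=\nu_X(\tau)=\nu_{X'}(\sigma)=\nu_{X'}(\tau).
\]
\end{lem}

\begin{proof}
It suffices to prove that $\nu_{X'}(\sigma)\geq\nu_X(\tau)$ with probability at least $1-\varepsilon$. The same then holds with $X$ and $X'$ interchanged, and $\sigma<\tau$ gives the equalities. By Observation~\ref{obs:invariant}(2), we may assume that $X$ is an initial segment.

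Apply Lemma~\ref{lem:average} in $\End(V)$, with $y$ the identity map and $\theta=2\sqrt D$, so that $\delta=0$. Write $\Pi=y_\ell$. Then
\[
\EE\sum_{x\in X'}\|\Pi x-\Pi\|^2\leq80\ell\cdot64\ell^2D\,2^{-\ell}.
\]
Hence the sum is at most $\sigma/4$, except with probability at most $20480\,\ell^32^{-\ell/4}<\varepsilon$. Assume that it is.

Let $U$ be the span of the eigenvectors of $Q_X$ with eigenvalue at most $\tau$, and let $v\in U$. Each entry of $X$ moves $v$ by at most $\sqrt\tau\|v\|$. By \eqref{eq:convex},
\[
\|v\Pi-v\|\leq\ell\sqrt\tau\|v\|=\tfrac12\|v\| .
\]
Thus $\Pi$ is injective on $U$, and
\[
Q_{X'}(v\Pi)\leq\tfrac14\sigma\|v\|^2\leq\sigma\|v\Pi\|^2 .
\]
The min-max principle gives $\nu_{X'}(\sigma)\geq\dim U=\nu_X(\tau)$.
\end{proof}

The small eigenvalues are therefore extremely small. Comparing $B$ with $B'$ shows that they are in fact zero.

\begin{prop}\label{prop:gap}
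With probability at least $99/100$, we have $\Fix(S)=\Fix(\rho(\pi))$, and $Q_S(v)\geq\tau\|v\|^2$ for all $v$ orthogonal to this subspace.
\end{prop}

\begin{proof}
For a tuple $X$, let $e(X)$ be the sum of the eigenvalues of $Q_X$ that are at most $\tau$. Let $P_X\in\End(V)$ be the orthogonal projection onto the span of the corresponding eigenvectors.

Apply Lemma~\ref{lem:count} to the pairs $S,B'$ and $B,B'$. Apply Proposition~\ref{prop:contract} to $(P_S;x_{n+1},\ldots,x_{5n})$, which is invariant by Observation~\ref{obs:invariant}(1). Let $\Omega$ be the event that all three conclusions hold, so that $\PP(\Omega)\geq1-5\varepsilon$. On $\Omega$ the projections $P_S$, $P_B$ and $P_{B'}$ have a common rank $k$, and $e(B)\leq D\sigma\leq2^{-\ell/4}$.

\emph{Step 1: On $\Omega$, the entries of $B$ move $P_S$ very little.} Let $v_1,\ldots,v_k$ be an orthonormal basis of the image of $P_B$. As the ranks are equal and $Q_S\leq Q_B$,
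\[
\|P_S-P_B\|^2=2\sum_i\|v_i-v_iP_S\|^2\leq\frac2\tau\sum_iQ_S(v_i)\leq\frac{2e(B)}\tau .
\]
For $x\in B$ we have $\|P_Bx-P_B\|^2\leq e(B)$, and so
\[
\|P_Sx-P_S\|\leq\sqrt{e(B)}+2\sqrt{2e(B)/\tau}\leq7\ell\sqrt{e(B)} .
\]

\emph{Step 2: On $\Omega$, we have $e(B')\leq e(B)/2$.} The entries $x_{n+1},\ldots,x_{n+\ell}$ belong to $B$, while those of $B'$ have index greater than $n+17\ell$. By Step~1, the element $y'\in\End(V)$ given by Proposition~\ref{prop:contract} satisfies
\[
\|y'-P_S\|\leq28\ell^32^{-\ell/8}\leq\tfrac12
\]
and
\[
\|y'x-y'\|\leq112\ell^32^{-\ell/4}\sqrt{e(B)}\qquad\text{for all }x\in B'.
\]
The first inequality shows that $y'$ maps the image of $P_S$ bijectively onto a $k$-dimensional subspace $U$, with an inverse of operator norm at most $2$. Hence the trace of the restriction of $Q_{B'}$ to $U$ is at most $4\sum_{x\in B'}\|y'x-y'\|^2$. This trace is at least the sum of the $k$ smallest eigenvalues of $Q_{B'}$, which is $e(B')$. Since $B'$ has $32\ell$ entries,
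\[
e(B')\leq128\cdot112^2\,\ell^72^{-\ell/2}\,e(B)\leq\tfrac12e(B).
\]

\emph{Step 3: Exchanging $B$ and $B'$.} By Observation~\ref{obs:invariant}(2), we also have $e(B)\leq e(B')/2$ with probability at least $1-5\varepsilon$. So with probability at least $1-10\varepsilon$, the event $\Omega$ occurs and $e(B)=0$. In that case $\dim\Fix(B)=k=\nu_S(\tau)$. As $\Fix(B)\subseteq\Fix(S)$, it follows that $\Fix(S)=\Fix(B)$ and that all nonzero eigenvalues of $Q_S$ exceed $\tau$.

In particular, Lemma~\ref{lem:generation} applies with $\eta=10\varepsilon$. Altogether we have excluded events of total probability at most $110\varepsilon$.
\end{proof}

\section{Finding a fixed point}\label{sec:fixed}

In this section we pass from the linear part to the affine action. We keep the notation $\ell,n,S,B,B',\varepsilon$ of Section~\ref{sec:eigenvalues}. The next proposition makes no assumption on the dimension.

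\begin{prop}\label{prop:fixed}
Let $\rho$ be an isometric action of $\pi$ with a finite orbit on a Euclidean space. Suppose that, with probability at least $99/100$, we have $Q_S(v)\geq2^{-\ell/4}\|v\|^2$ for all vectors $v$. Then $\rho$ fixes a point.
\end{prop}

\begin{proof}
For a tuple $X$ put $E_X(y)=\sum_{x\in X}d(yx,y)^2$. This is a nonnegative quadratic polynomial with quadratic part $Q_X$. This time let $e(X)$ be its minimum.

Let $\Omega$ be the event in the statement; it is determined by $S$. On $\Omega$, the function $E_S$ has a unique minimiser $y_S$, and $E_S(y)=e(S)+Q_S(y-y_S)$. If $y_B$ minimises $E_B$, then
\[
2^{-\ell/4}d(y_B,y_S)^2\leq E_S(y_B)\leq e(B).
\]
Hence every $x\in B$ satisfies
\[
d(y_Sx,y_S)\leq d(y_Bx,y_B)+2d(y_B,y_S)\leq3\cdot2^{\ell/8}\sqrt{e(B)} .
\]

Conditioned on $\Omega$, the configuration $(y_S;x_{n+1},\ldots,x_{5n})$ is invariant. By Proposition~\ref{prop:contract}, with conditional probability at least $1-\varepsilon$ there is a point that every entry of $B'$ moves by at most $48\ell^22^{-\ell/8}\sqrt{e(B)}$. In that case
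\[
e(B')\leq32\cdot48^2\,\ell^52^{-\ell/4}\,e(B)\leq\tfrac12e(B).
\]
Thus $\PP(e(B')>e(B)/2)\leq0.011$. By Observation~\ref{obs:invariant}(2), the same bound holds with $B$ and $B'$ interchanged. Therefore $\PP(e(B)\neq0)\leq0.022$.

If $\Omega$ occurs and $e(B)=0$, then $\Fix(S)=\Fix(B)=\{y_S\}$. This happens with probability at least $0.968$. By Lemma~\ref{lem:generation} with $\eta=0.032$, we have $\Fix(S)=\Fix(\rho(\pi))$ with probability at least $0.68$. These two events meet, and so $\Fix(\rho(\pi))$ is not empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Take $\ell=\lfloor g/80\rfloor$. Then $\ell\geq250$ and $\ell/4\geq1+g/400$. The linear part of the action has a finite orbit, so Proposition~\ref{prop:gap} applies to it. It fixes no nonzero vector, and $\tau\geq2^{-\ell/4}$. Hence the hypothesis of Proposition~\ref{prop:fixed} holds.
\end{proof}

We can now complete the proofs of the results stated in the introduction.

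\begin{proof}[Proof of the Main Theorem]
First let $\pi'$ be normal, with $G=\pi/\pi'$. The subgroup $\Gamma\leq\Mod$ that fixes the homomorphism $\pi\to G$ has finite index. By Shapiro's lemma there is a $\Gamma$-equivariant isomorphism
\[
H^1(\pi';\CC)\cong H^1(\pi;\CC[G])\cong\bigoplus_VH^1(\pi;V)^{\oplus\dim V},
\]
where $V$ runs through the irreducible complex representations of $G$. The summands are the isotypic components. So let $\dim V\leq2^{g/400}$, and let $z\in H^1(\pi;V)$ have a finite $\Gamma$-orbit. We must show that $z=0$.

Suppose that $V$ is nontrivial, and give it a $G$-invariant inner product. The affine action defined by $z$ has a finite orbit, and its real dimension is at most $2^{1+g/400}$. It fixes a point by Theorem~\ref{thm:affine}. Hence $z=0$.

Suppose that $V$ is trivial, so that $z$ is a homomorphism $\pi\to\CC$. The nonseparating simple loops $a_i$, $b_i$ and $a_gc_j$ generate $\pi$. If $z\neq0$, then $z(\gamma)\neq0$ for one of them. Let $T$ be the Dehn twist about a curve freely homotopic to $\gamma$, and let $\gamma'$ cross this curve once. Then $z(T^m\gamma')=z(\gamma')\pm mz(\gamma)$, so the orbit of $z$ is infinite. Hence again $z=0$.

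Finally, let $\pi'$ be any subgroup of index at most $2^{g/400}$, and let $\pi''$ be its normal core. Restriction embeds $H^1(\pi';\CC)$ in $H^1(\pi'';\CC)$, equivariantly for the stabiliser of $\pi'$. The image is fixed by $\pi'/\pi''$. So it lies in the isotypic components of those irreducible representations of $\pi/\pi''$ that have a nonzero $\pi'$-fixed vector. By Frobenius reciprocity these have dimension at most $[\pi:\pi']$, and the Galois case applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ivanov}]
The subgroup $\pi'=\pi\cap\Gamma$ is normal in $\Gamma$, and conjugation induces the natural action of $\Gamma$ on it. The restriction of a homomorphism $\Gamma\to\QQ$ is therefore a $\Gamma$-fixed element of $H^1(\pi';\CC)$. It vanishes by the proof of the Main Theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alt}]
Let $G$ be the deck group. By the Main Theorem we may assume that $d\geq8$, so that $G$ is $6$-transitive. We use two published results. First, every $6$-transitive subgroup of $\Sym(d)$ contains $\Alt(d)$ \cite{Cam}. Second, every connected Cayley graph of $G$ has diameter at most $L=\exp(C_0(\log d)^4\log\log d)$, with $C_0$ an absolute constant \cite{HS}. Put $\ell=\lfloor g/80\rfloor$. If $C$ is large enough, then $\ell\geq250$, and both $d^6+1$ and $L^2$ are at most $2^{\ell/4}$.

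Apply Proposition~\ref{prop:gap} to the sum of the sign representation and the permutation representation on ordered $6$-tuples of distinct points. With probability at least $99/100$, the image of $\varphi(a_1),\ldots,\varphi(a_n)$ in $G$ generates a $6$-transitive subgroup, which contains an odd permutation if $G$ does. It then generates $G$.

Let $V$ be any nontrivial irreducible unitary representation of $G$, and let $v\in V$. The mean of $\|vh-v\|^2$ over $h\in G$ is $2\|v\|^2$, so some $h$ moves $v$ by at least $\|v\|$. Writing $h$ as a word of length at most $L$ in these generators and their inverses gives
\[
Q_S(v)\geq L^{-2}\|v\|^2\geq2^{-\ell/4}\|v\|^2 .
\]
Hence Proposition~\ref{prop:fixed} applies to every affine action with linear part $V$ and a finite orbit. We conclude as in the proof of the Main Theorem.
\end{proof}

\end{document}
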